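\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=23mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}

\title{String graphs with no large clique are $(\log\log n)^{O(1)}$-colorable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
String graphs, the intersection graphs of curves in the plane, become sparse once a complete bipartite graph is forbidden. The effect of forbidding a clique is much less understood. The largest chromatic number of a $K_r$-free string graph on $n$ vertices was known to lie between $\Omega_r((\log\log n)^{r-2})$ and $(\log n)^{O(\log r)}$.

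We close this exponential gap by proving the upper bound $(\log\log n)^{C(r)}$ for every $r$, with no restriction on the curves or on how often they cross. This confirms a possibility raised by Rok and Walczak, and it is best possible up to the value of $C(r)$.
\end{abstract}

\section{Introduction}

A \emph{string graph} is the intersection graph of a finite family of curves in the plane. How sparse must such a graph be if it avoids a fixed subgraph? When the subgraph is $K_{s,s}$, this is Zarankiewicz's problem, and the answer is known: the average degree is $O(s\log s)$ \cite{FP,Lee}. Hunter, Milojevi\'c, Sudakov and Tomon \cite{HMST} derived this bound, and many other geometric ones, from a structural theorem on \emph{degree-bounded} families. These are the hereditary families whose $K_{s,s}$-free members have average degree bounded in terms of $s$.

When the forbidden subgraph is a clique, the degrees can be large, and the natural measure of sparsity is the chromatic number. Tomon \cite{Tom} recently showed that the $n$-vertex $K_r$-free members of any degree-bounded family have chromatic number $n^{o(1)}$. In this paper, we find the correct scale for string graphs.

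\subsection{Coloring string graphs}

Erd\H{o}s asked whether triangle-free intersection graphs of segments have bounded chromatic number. Pawlik, Kozik, Krawczyk, Laso\'n, Micek, Trotter and Walczak \cite{Paw} showed that they do not. They represented the graphs of Burling \cite{Bur} by segments, obtaining chromatic number $\Omega(\log\log n)$, and asked for the true growth rate. Krawczyk and Walczak \cite{KW} then constructed $K_r$-free string graphs with chromatic number $\Omega_r((\log\log n)^{r-2})$.

The general upper bounds are exponentially larger. For segments, the bound $O_r(\log n)$ is due to McGuinness \cite{McG} when $r=3$ and to Suk \cite{Suk} for all $r$; see \cite{Tom2} for a recent account. For arbitrary curves, Fox and Pach \cite{FP} proved the bound $(\log n)^{O(\log r)}$. Doubly logarithmic bounds appear in the literature for special classes, such as rectangle and subtree overlap graphs \cite{KPW,KW} and triangle-free intersection graphs of L-shapes \cite{WalL}. Rok and Walczak \cite{RW}, and later Davies, Krawczyk, McCarty and Walczak \cite{DKMW}, suggested that such a bound might hold for all string graphs of bounded clique number. We prove that it does. All logarithms are binary.

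\begin{theorem}\label{thm:main}
For every $r\ge 3$ there is $C=C(r)$ such that every $K_r$-free string graph on $n\ge16$ vertices has chromatic number at most $(\log\log n)^{C}$.
\end{theorem}

By the construction in \cite{KW}, the exponent must be at least $r-2$. Ours is much larger, and we do not determine the optimal value.

\subsection{Independent sets and other surfaces}

Fox, Pach and Suk \cite{FPS} showed that a $K_r$-free string graph has an independent set of size $n/(\log n)^{O(\log r)}$, and a $K_{r-1}$-free induced subgraph on $\Omega(n/\log^2 n)$ vertices. For fixed $r$, taking a largest color class improves both results.

\begin{corollary}
Every $K_r$-free string graph on $n\ge16$ vertices has an independent set of size at least $n/(\log\log n)^{C(r)}$.
\end{corollary}

This is again sharp up to the exponent, as Walczak \cite{WalI} found triangle-free segment graphs with independence number $O(n/\log\log n)$. Theorem~\ref{thm:main} also extends beyond the plane.

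\begin{corollary}\label{cor:surface}
Every $K_r$-free intersection graph of $n\ge16$ curves on a closed surface of Euler genus $g$ has chromatic number at most $(\log\log n)^{C(r,g)}$.
\end{corollary}

\subsection{Key tool: compatible cliques}

We prove a stronger statement, which is better suited to induction. A \emph{literal} is a pair $(x,+)$ or $(x,-)$, where $x$ is an arbitrary variable. A \emph{term} is a set of literals in which no variable occurs with both signs. Two terms are \emph{compatible} if their union is a term.

\begin{theorem}\label{thm:terms}
For all integers $r\ge2$ and $q,s\ge0$ there is $C$ such that the following holds for $n\ge16$. Let $G$ be a $K_r$-free string graph with at most $n$ vertices, each of which carries a term of size at most $s$. If no $q+1$ pairwise adjacent vertices have pairwise compatible terms, then $\chi(G)\le(\log\log n)^C$.
\end{theorem}

Theorem~\ref{thm:main} is the case $s=0$, $q=r-1$. To see why terms help, consider curves in a strip that is cut by disjoint transversal rungs, similar to the ladders of \cite{HMST}. Suppose that each curve crosses a nonempty interval of rungs. The members of a clique then cross a common rung, unless one of them ends in a gap $x$ between rungs where another begins. The literals $(x,-)$ and $(x,+)$ make such a pair incompatible. Thus, if the rungs are curves of the family, every compatible clique extends to a larger clique.

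\paragraph{Organization.} Section~\ref{sec:prelim} collects tools, deduces Corollary~\ref{cor:surface} and outlines the main proof. Section~\ref{sec:tripod} develops the observation about rungs, and Section~\ref{sec:cut} constructs the decompositions that we use. We combine them in Section~\ref{sec:escape}, and finish the proof of Theorem~\ref{thm:terms} in Section~\ref{sec:proof}.

\section{Preliminaries and a short application}\label{sec:prelim}

\subsection{Conventions and tools}

We work on the sphere, with piecewise linear curves. Every string graph can be represented by simple arcs, called \emph{strings}, in general position: two strings meet in finitely many proper crossings, and no three share a point. Auxiliary curves are chosen in general position with respect to the strings. A string \emph{intersects} itself, but \emph{crosses} only other strings. We write $\chi(X)$ for the chromatic number of the intersection graph of $X$.

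A \emph{disc} is a closed topological disc. A string is \emph{inside} a disc $D$ if it lies in the interior of $D$. A \emph{chord} of $D$ is an arc with both ends on $\partial D$ and all other points in the interior. A \emph{piece} of a string $y$ in $D$ is a component of $y\cap D$. It is an \emph{outer piece} if $y$ is not inside $D$, and in this case it has an end on $\partial D$. If a connected union of strings is disjoint from a nonempty compact connected set $O$, then these strings are inside some disc disjoint from $O$.

Apart from classical facts, we use only the following result.

\begin{theorem}[Rok and Walczak \cite{RW}]\label{thm:outer}
For every $r$ there is $c=c(r)$ with the following property. Consider finitely many arcs in a disc, each with one end on the boundary and all other points in the interior. If no $r$ of them pairwise intersect, then they can be colored with $c$ colors so that arcs of the same color are disjoint.
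\end{theorem}

In general position this also applies to chords, since we can shorten them slightly.

An edge \emph{leaves} a subtree of a tree if exactly one of its ends is in the subtree. In a tree of maximum degree at most $3$, a \emph{cell} is a subtree with at most two leaving edges. We need three standard facts.
\begin{itemize}
\item[(T1)] For any set $Y$ of nodes of a tree, some node \emph{halves} $Y$: after its deletion, each component contains at most $|Y|/2$ nodes of $Y$.
\item[(T2)] If a family of subtrees has no three pairwise disjoint members, then a set of at most two nodes meets all of them.
\item[(T3)] Any set of $M$ nodes of a cell $S$ extends to a set of at most $2M+4$ nodes whose deletion splits $S$ into cells.
\end{itemize}
For (T3), add the ends in $S$ of the edges leaving $S$, and then the branching nodes of the smallest subtree containing all chosen nodes.

Finally, we use the layering argument of Gy\'arf\'as \cite{Gy}. Partition a connected graph into \emph{layers} by the distance from a fixed vertex. Distinct layers of the same parity have no edges between them, so some layer has at least half the chromatic number of the graph.

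\subsection{Curves on surfaces}

\begin{proof}[Proof of Corollary~\ref{cor:surface} assuming Theorem~\ref{thm:main}]
We use induction on $r$ and $g$, the cases $r=2$ and $g=0$ being known. It suffices to color one layer $Z$ of a connected family of strings. Layers $0$ and $1$ are $K_{r-1}$-free, so let $Z$ be layer $d\ge2$. The union $O$ of the layers up to $d-2$ is connected and disjoint from $Z$. Fix a point $o\in O$. For each $z\in Z$, choose a neighbor $f(z)$ in layer $d-1$ and a path $\pi_z$ from $o$ to $z$ in $O\cup f(z)$. Each crossing of strings $z,z'\in Z$ determines a closed walk along $\pi_z,z,z',\pi_{z'}$.

If all these walks are contractible, lift each $z$ along $\pi_z$ to the universal cover, starting from a fixed lift of $o$. The lifts have the same intersection graph as $Z$, and Theorem~\ref{thm:main} applies. Otherwise, one walk contains a non-contractible simple closed curve. The strings of $Z$ that meet it intersect one of $z,z',f(z),f(z')$, so we can color them by induction on $r$. Cutting along the curve places the other strings on one or two surfaces of smaller Euler genus.
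\end{proof}

\subsection{The induction and an outline}

We prove Theorem~\ref{thm:terms} by lexicographic induction on $(r,q,s)$. The cases $r=2$ and $q=0$ are trivial. For the rest of the paper, fix $r\ge3$, $q\ge1$, $s\ge0$ and a family $\cS$ of strings with terms as in the theorem. Strings are called compatible if their terms are. Implicit constants depend only on $r,q,s$, and we may assume that $n$ is large. Put
\[
c=c(r),\qquad L=\lfloor\log n\rfloor+1,\qquad \lambda=\lceil\log L\rceil,\qquad s'=s+4(2s+1)^{qs}.
\]
By induction, there is $1\le\xi\le(\log\log n)^{O(1)}$ such that $\chi(X)\le\xi$ whenever $X\subseteq\cS$ satisfies one of the following conditions.
\begin{itemize}
\item[(a)] $X$ is $K_{r-1}$-free.
\item[(b)] The terms of all strings of $X$ contain a common literal. (Delete it to reduce $s$.)
\item[(c)] $X$ can be given new terms of size at most $s'$ so that no $q$ strings are pairwise crossing and pairwise compatible.
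\end{itemize}
By (a), the strings intersecting any given string have chromatic number at most $2\xi$. Our goal is to show that $\chi(\cS)\le\lambda^{O(1)}\xi$.

The proof builds a sequence of nested discs. At each stage, the chromatic number drops by a factor $O(\lambda)$, and every surviving string gains a new neighbor that leaves the disc. We make sure that the new neighbors do not simply run parallel to the old ones: they reach boundaries that the old ones avoid. The strings that fail to do so lie in thin strips with rungs, and can be colored using (c). After a bounded number of stages, planarity gives a contradiction.

Several ingredients have precedents. The decomposition in Section~\ref{sec:cut} adapts the spanning tree argument of Lipton and Tarjan \cite{LT}. Two successive logarithmic reductions, the first given by a balanced tree, also underlie the bounds in \cite{KPW,KW}. The repeated systems of neighbors, and the use of a largest clique in Claim~\ref{cl:columns}, follow the multicover arguments of Chudnovsky, Scott and Seymour \cite{CSS}.

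\section{Guarded arcs without tripods}\label{sec:tripod}

An arc $p$ is \emph{guarded} if it comes with a string $y(p)\in\cS$, its \emph{guard}, such that every string meeting $p$ intersects $y(p)$. For example, an arc that runs on or very close to a string is guarded by that string.

A \emph{tripod} for three disjoint arcs $p_1,p_2,p_3$ is an embedded copy of $K_{1,3}$ that meets $p_1\cup p_2\cup p_3$ exactly in its three leaves, one on each arc. It may cross any other arc or string.

\begin{lemma}\label{lem:tripod}
Let $E$ be a disc and let $P$ be a finite family of pairwise disjoint guarded arcs. Suppose that the interior of $E$ contains no end of an arc of $P$ and no tripod for three arcs of $P$. Let $X$ be a set of strings inside $E$, each of which crosses an arc of $P$, and none of which is the guard of an arc of $P$. Then $\chi(X)=O(\xi)$.
\end{lemma}

\begin{proof}
The arcs of $P$ pass through the interior of $E$ in disjoint chords. Let $T$ be the tree whose nodes are the resulting regions and whose edges are these chords. Each edge is \emph{marked} by the arc that contains it, and one arc may mark many edges. The regions and chords met by $z\in X$ form a subtree $T(z)$ with at least one edge. The subtrees of crossing strings share a node. Root $T$, and call the node of $T(z)$ closest to the root the \emph{top} of $z$.

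The absence of tripods gives the following property.
\begin{equation}\label{eq:two}
\text{For every subtree $S$, at most two arcs mark an edge leaving $S$ but no edge of $S$.}
\end{equation}
Indeed, the regions and chords of $S$ form a connected open set. Three such arcs would be disjoint from this set and accessible from it, which yields a tripod.

We prove the next statement by induction on $i=0,\dots,s$.
\begin{quote}
$(*_i)$ Let $X'\subseteq X$, and let each $p\in P$ have a set $A(p)$ of at most $i$ literals. Suppose that every string of $X'$ crossing $p$ either has a literal of $A(p)$ in its term or is compatible with $y(p)$. Then $\chi(X')=O(\xi)$.
\end{quote}
The lemma follows from $(*_s)$, with $A(p)$ consisting of the opposites of the literals of $y(p)$.

Call a set $\Lambda$ of literals \emph{small} if $|\Lambda|\le qs$, and say that $\Lambda$ \emph{blocks} $p$ if $\Lambda\cap A(p)\ne\varnothing$. For a subtree $S$, let $S[\Lambda]$ be the largest subtree containing $S$ in which every mark either occurs on $S$ or is blocked by $\Lambda$. Let $F(S,\Lambda)$ be the set of marks of the edges leaving $S[\Lambda]$. By maximality, none of these marks occurs on $S[\Lambda]$ or is blocked by $\Lambda$. Hence $|F(S,\Lambda)|\le2$ by \eqref{eq:two}. Put
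\[
F(S)=\bigcup_{\Lambda\text{ small}}F(S,\Lambda),\qquad A(S)=\bigcup_{p\in F(S)}A(p).
\]
We regard a single node as a subtree without edges.

\begin{claim}\label{cl:frontier}
We have $|F(S)|\le2(2s+1)^{qs}$. Moreover, for every small $\Lambda$ there is $\Lambda'\subseteq A(S)$ with $S[\Lambda']=S[\Lambda]$.
\end{claim}

\begin{proof}
Start with $\Lambda'=\varnothing$. While $\Lambda$ blocks some $p\in F(S,\Lambda')$, add a literal of $\Lambda\cap A(p)$ to $\Lambda'$. This literal is new, since $\Lambda'$ does not block $p$. So the process stops within $qs$ steps, and then $S[\Lambda']=S[\Lambda]$. At each step, the added literal comes from a list of at most $2s$ literals determined by the current $\Lambda'$. Thus at most $(2s+1)^{qs}$ final sets occur as $\Lambda$ varies.
\end{proof}

Call $z\in X'$ \emph{short} if some small set blocks every mark of $T(z)$, and \emph{long} otherwise.

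\medskip\noindent\textbf{Long strings.}
Introduce a new variable for each arc of $P$. Extend the term of each long string $z$, with top $v$, by the literals
\[
(p,+)\ \text{ for those $p\in F(v)$ that $z$ crosses},\qquad (p,-)\ \text{ for all $p\in F(T(z))$}.
\]
As $z$ crosses no arc of $F(T(z))$, the result is a term, and its size is at most $s'$.

Suppose that $Q$ is a clique of $q$ long strings whose new terms are pairwise compatible. Let $\Lambda$ be the union of their old terms, which is small. Choose $u\in Q$ whose top $v$ is furthest from the root. Every $T(z)$ with $z\in Q$ meets $T(u)$, and so contains $v$. Since $u$ is long, $T(u)$ contains an edge leaving $v[\Lambda]$. Let $p$ be its mark. Then $u$ has the literal $(p,+)$, and $\Lambda$ does not block $p$.

If some $z\in Q$ did not cross $p$, then the same edge would leave $T(z)[\Lambda]$, because this subtree contains $v[\Lambda]$ and has no edge marked $p$. So $z$ would have the literal $(p,-)$, contrary to compatibility. Therefore all members of $Q$ cross $p$, and hence cross $y(p)$. None of them has a literal of $A(p)$, so in the old terms they are all compatible with $y(p)$. This gives a compatible clique of size $q+1$, which is impossible. By (c), the long strings have chromatic number at most $\xi$.

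\medskip\noindent\textbf{Short strings.}
If $i=0$ there are none, so let $i\ge1$. For a node $v$, let $R(v)$ be the union of the subtrees $v[\Lambda]$ over all small $\Lambda$. It has three properties:
\begin{itemize}
\item if $z$ is short and $v\in T(z)$, then $T(z)\subseteq R(v)$;
\item every edge leaving $R(v)$ has its mark in $F(v)$;
\item every mark on $R(v)$ is blocked by $A(v)$, by Claim~\ref{cl:frontier}.
\end{itemize}

Partition $T$ into \emph{blocks} from the root downwards. A block started at $v$ consists of $v$ and its descendants in $R(v)$. The first block starts at the root, and a new block starts at the lower end of each edge that leaves a block downwards. Let $X_B$ be the set of short strings with top in the block $B$.

If two strings cross, then the subtree of one contains the top of the other. By the first property, the subtree of a short string cannot contain both the starting node of a block and a node below that block. Hence strings from different sets $X_B,X_{B'}$ can cross only if one block is a child of the other. It follows that the short strings have chromatic number at most $2\max_B\chi(X_B)$.

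Let $B$ start at $v$. The strings of $X_B$ whose subtrees are not contained in $B$ cross an arc of $F(v)$, so they intersect one of $O(1)$ guards. The strings having a literal of $A(v)$ form $O(1)$ sets as in (b). The remaining strings of $X_B$ satisfy the hypothesis of $(*_{i-1})$: use $A(p)\setminus A(v)$ for the arcs that mark an edge of $B$, and the empty set for the others. Thus $\chi(X_B)=O(\xi)$, which proves $(*_i)$.
\end{proof}

\section{Cutting a disc along strings}\label{sec:cut}

A \emph{grounded pair} $(D,Z)$ consists of a disc $D$ and a nonempty set $Z$ of strings inside $D$, each of which crosses an outer piece in $D$. For each grounded pair, we use Theorem~\ref{thm:outer} to fix a coloring of all outer pieces with colors $1,\dots,c$, in which pieces of the same color are disjoint.

\begin{lemma}\label{lem:chords}
Let $(D,Z)$ be a grounded pair and let $b$ be a color. There is a finite family $\cC$ of pairwise disjoint chords of $D$ such that
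\begin{itemize}
\item[(i)] no chord meets an outer piece of color $b$;
\item[(ii)] every string of $Z$ crosses a chord;
\item[(iii)] each region into which $\cC$ cuts $D$ is bounded by at most three chords;
\item[(iv)] on each chord, the crossings with $Z$ are covered by at most $4c$ pairwise disjoint guarded subarcs.
\end{itemize}
\end{lemma}

\begin{proof}
Let $H$ be the plane graph formed by the outer pieces and the strings of $Z$, with vertices at all crossings and ends.

\medskip\noindent\textbf{Step 1: A spanning forest.}
Let $\cA_1,\dots,\cA_c$ be the color classes of outer pieces, with color $b$ listed first. Cut the strings of $Z$ at their crossings with outer pieces. Each resulting arc runs in a face of the plane graph formed by $\partial D$ and the outer pieces, and has an end on the boundary of that face. This graph is connected, so its faces are open discs. Apply Theorem~\ref{thm:outer} in each face, slightly shrunk. This divides the arcs into classes $\cA_{c+1},\dots,\cA_{2c}$ such that two arcs of one class can meet only on an outer piece.

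For each arc in these $2c$ classes, choose one end as its \emph{base}. The base lies on $\partial D$ for the first $c$ classes, and on an outer piece for the others. Given a vertex $v$ of $H$ not on $\partial D$, take the least $i$ such that $v$ lies on an arc of $\cA_i$. This arc is unique. Let the parent of $v$ be the next vertex on it in the direction of its base.

As we follow parents, $i$ never increases, and while $i$ is constant we move along a single arc. We therefore obtain a spanning forest of $H$ rooted at the vertices on $\partial D$, in which every path to a root consists of at most $2c$ subarcs of strings. A path that reaches a piece of color $b$ follows that piece to the root.

\medskip\noindent\textbf{Step 2: Triangulating the rest.}
Let $N$ be a very thin regular neighborhood of the forest in $D$. Each component of $N$ is a thickened tree that meets $\partial D$ in one short arc, its \emph{mouth}. So the closure $D^\circ$ of $D\setminus N$ is a disc, and $H\cap D^\circ$ consists of disjoint chords of $D^\circ$.

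Select the ends of these chords. For each $z\in Z$, also select a point of $\partial D^\circ$ next to an end of $z$. If necessary, select further points next to vertices so that there are at least three. View the selected points as the vertices of a polygon, and triangulate it so that the chords of $H\cap D^\circ$ are sides or diagonals. Push all sides and diagonals slightly apart and off $H$. This gives pairwise disjoint chords of $D^\circ$ that avoid $H$, with at most three of them around each region. Every end of a chord is next to a vertex of $H$.

\medskip\noindent\textbf{Step 3: Extending the chords.}
Continue each chord from both ends through $N$ to $\partial D$, following the forest paths to the roots. The ends lie on the boundaries of thickened trees, so these extensions can be drawn as disjoint parallel lanes. The cyclic order of the ends is preserved, and (iii) holds.

A component of $N$ meets at most one piece of color $b$, and it does so in a single arc starting at the mouth. Each lane can stay on the side of this arc on which it arrives, which gives (i). For each $z\in Z$, some lane runs along a terminal edge of $z$. Bending the lanes near this edge, we make one of them cross $z$, which gives (ii). Finally, a chord meets $Z$ only in its two lanes. Each lane consists of at most $2c$ arcs, and each of these runs very close to a single string. Shortening these arcs slightly gives (iv).
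\end{proof}

Let $T$ be the tree whose nodes are the regions in (iii) and whose edges are the chords of $\cC$. It has maximum degree at most $3$. Each $z\in Z$ determines a subtree $T(z)$ with at least one edge. For a subtree $S$, the union $D(S)$ of its closed regions is a disc, and $z$ is inside $D(S)$ exactly when $T(z)\subseteq S$. If $v\in T(z)$, then $z$ crosses a chord incident to $v$. So (iii) and (iv) give
\begin{equation}\label{eq:node}
\chi\big(\{z\in Z: v\in T(z)\}\big)=O(\xi)\qquad\text{for every node }v.
\end{equation}

The next lemma lets us compare the trees obtained from different colors.

\begin{lemma}\label{lem:pierce}
Let $P$ be any family of $m$ pairwise disjoint guarded arcs in $D$. There is a set $Y$ of at most $4m^3$ nodes of $T$ such that the strings $z\in Z$ that cross an arc of $P$ and satisfy $T(z)\cap Y=\varnothing$ have chromatic number $O(\xi)$.
\end{lemma}

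\begin{proof}
Fix three arcs of $P$, and consider the subtrees $S$ such that the interior of $D(S)$ contains a tripod for them. Three disjoint such subtrees would give three disjoint tripods. Contracting the three arcs would then give a plane drawing of $K_{3,3}$. So by (T2), at most two nodes meet all these subtrees. Put such nodes into $Y$ for every triple.

For each end of an arc of $P$, add a node whose closed region contains it. For each guard $y(p)$ that lies in $Z$, add a node of $T(y(p))$. Then $|Y|\le2\binom m3+3m\le4m^3$. For every component $S$ of $T-Y$, Lemma~\ref{lem:tripod} applies to the strings in question that are inside $D(S)$. Strings from different components are disjoint, so the lemma follows.
\end{proof}

\section{Finding neighbors that escape}\label{sec:escape}

A \emph{room} in $D$ is a disc $E\subseteq D$ bounded by at most two disjoint chords of $D$, its \emph{walls}, and at most two arcs of $\partial D$, its \emph{gates}. If $S$ is a cell of the tree above, then $D(S)$ is a room. The following lemma performs one stage of the proof.

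\begin{lemma}\label{lem:stage}
For every grounded pair $(D,Z)$ there are rooms $E_1,\dots,E_c$ in $D$ and a set $Z'\subseteq Z$ of strings inside all of them such that
\begin{itemize}
\item[(i)] for each $b$, the walls of $E_b$ avoid the outer pieces of color $b$ in $D$;
\item[(ii)] every $z\in Z'$ crosses a string of $Z$ that is inside none of $E_1,\dots,E_c$;
\item[(iii)] $\chi(Z')\ge\chi(Z)/(\lambda+1)-O(\lambda^3\xi)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $T_1,\dots,T_c$ be the trees given by Lemma~\ref{lem:chords} for the $c$ colors. We decompose them simultaneously. Whenever some strings are cut in one tree, we use Lemma~\ref{lem:pierce} to make the other trees catch up.

\medskip\noindent\textbf{Step 1: The decomposition.}
A \emph{box} is a tuple $B=(S_1,\dots,S_c)$, where $S_b$ is a cell of $T_b$. A string $z\in Z$ \emph{belongs} to $B$ if $T_b(z)\subseteq S_b$ for all $b$, and \emph{escapes} $B$ if $T_b(z)\not\subseteq S_b$ for all $b$.

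We build a rooted tree of boxes, starting with $(T_1,\dots,T_c)$ at depth $0$ and processing the depths $0,\dots,L-1$ in order. For each $b$, a box will have a list of at most $\lambda^2+1$ \emph{targets}, which are sets of nodes of $T_b$. To process the box, choose for each target $Y$ a node of $S_b$ that halves $Y\cap S_b$. Extend these nodes by (T3) to a set of $O(\lambda^2)$ nodes, and delete that set from $S_b$. The children of the box are all tuples formed by one remaining cell for each $b$. Thus a box has $\lambda^{O(1)}$ children.

For each $b$, one target is on the list of every box: a fixed set of at most $n$ nodes that meets every $T_b(z)$. Since $n<2^L$, no string belongs to a box of depth $L$.

The other targets come from \emph{windows}. A window is a pair $(B,w)$, where $w\in\{1,2,4,\dots,2^{\lambda-1}\}$ and the depth $j$ of $B$ is divisible by $w$. Consider the nodes of $T_a$ deleted at $B$ or at its descendants of depth less than $j+w$. Let $P_a$ consist of the guarded arcs given by Lemma~\ref{lem:chords}(iv) on the chords incident to these nodes. These arcs are pairwise disjoint, and $|P_a|\le\lambda^{O(w)}$. Apply Lemma~\ref{lem:pierce} to $P_a$ and $T_b$, and let $Y_b(B,w)$ be the union of the resulting sets over $a=1,\dots,c$. As $n$ is large,
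\[
|Y_b(B,w)|\le\lambda^{O(w)}<2^{\lambda w}.
\]
We make $Y_b(B,w)$ a target for all descendants of $B$ whose depth lies in $[j+w,\,j+(\lambda+1)w)$. It is already defined when these boxes are processed. A box receives at most $\lambda$ such targets for each $b$ and each of the $\lambda$ values of $w$, so the lists have the promised length. After $\lambda w$ halvings, no node of the target remains. That is,
\begin{equation}\label{eq:clear}
S_b\cap Y_b(B,w)=\varnothing\quad\text{for every descendant $(S_1,\dots,S_c)$ of $B$ of depth at least $j+(\lambda+1)w$.}
\end{equation}

Strings that belong to different boxes of the same depth are disjoint, since their subtrees in some $T_b$ are disjoint. Let the \emph{level} $\ell(z)$ be the largest depth of a box to which $z$ belongs. Then some $T_a(z)$ contains a node deleted at that box. By \eqref{eq:node}, the strings of any one level have chromatic number $O(\lambda^2\xi)$.

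\medskip\noindent\textbf{Step 2: Trapped strings.}
Let $u\in Z$ and $w\in\{1,2,4,\dots,2^{\lambda-1}\}$, and let $B$ be the box of $u$ at depth $j=w\lfloor\ell(u)/w\rfloor$. We call $u$ \emph{$w$-trapped} if $T_b(u)\cap Y_b(B,w)=\varnothing$ for some $b$.

For fixed $w$ and $j$, the $w$-trapped strings with level in $[j,j+w)$ have chromatic number $O(\xi)$. Indeed, different boxes $B$ can be colored separately. Within one box, each such string crosses an arc of some $P_a$, and Lemma~\ref{lem:pierce} applies to each of the $c^2$ pairs $(a,b)$.

Let $w(u)$ be the least $w$ for which $u$ is not $w$-trapped, with $w(u)=2^\lambda$ if there is none. Put
\[
\ell^+(u)=\min\{\ell(u)+(\lambda+1)w(u),\,L-1\}.
\]
Let $\ell^-(u)$ be the least $d\le\ell(u)$ such that some neighbor of $u$ in $Z$ escapes the box of $u$ at depth $d$. If there is no such $d$, put $\ell^-(u)=\ell(u)$. Define the interval of integers $J(u)=[\ell^-(u),\ell^+(u)]$.

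\begin{claim}\label{cl:intervals}
If $u,z\in Z$ cross, then $J(u)\cap J(z)\ne\varnothing$.
\end{claim}

\begin{proof}
Assume that $\ell(u)\le\ell(z)$. If $\ell(z)\le\ell^+(u)$, then $\ell(z)$ lies in both intervals. Otherwise $\ell^+(u)<L-1$. Writing $w=w(u)$, we then have $\ell^+(u)=\ell(u)+(\lambda+1)w$ and $w<2^\lambda$, so $u$ is not $w$-trapped. As $u$ and $z$ cross, they belong to the same boxes up to depth $\ell(u)$. By \eqref{eq:clear}, $u$ escapes the box of $z$ at depth $\ell^+(u)$. So $\ell^+(u)$ lies in both intervals.
\end{proof}

\noindent\textbf{Step 3: Choosing a depth.}
For each $z$, choose $d(z)\in J(z)$ so that $d(z)+1$ is divisible by the highest possible power of two. There are at most $\lambda+1$ possible powers. If two crossing strings have the same power, then they have the same value of $d$. Otherwise, by Claim~\ref{cl:intervals}, their intervals would cover all integers between the two values, and one of these gives a higher power. Hence for some $d$, the set $U=\{z\in Z:d\in J(z)\}$ satisfies $\chi(U)\ge\chi(Z)/(\lambda+1)$.

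Consider the strings $z\in U$ with $\ell(z)\le d$ and $w(z)=w$. Their levels lie in $[d-(\lambda+1)w,\,d]$. If $w=1$, they occupy $O(\lambda)$ levels, and have chromatic number $O(\lambda^3\xi)$. If $w\ge2$, they are $(w/2)$-trapped, and Step~2 covers them by $O(\lambda)$ sets of chromatic number $O(\xi)$. Summing over $w$, the strings of $U$ with level at most $d$ have chromatic number $O(\lambda^3\xi)$.

Every other $z\in U$ satisfies $\ell^-(z)\le d<\ell(z)$. A string that escapes a box also escapes its descendants, so $z$ has a neighbor that escapes its box at depth $d$. Group these strings by that box. Let $Z'$ be a group with the largest chromatic number, and let $(S_1,\dots,S_c)$ be its box. The rooms $E_b=D(S_b)$ have the required properties. If there are no such strings, take $Z'=\varnothing$ and $E_b=D$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:terms}]
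Let $h=(r-1)R(r,r,c+2)$, where $R$ denotes the three-color Ramsey number. We show that $\chi(\cS)\le K\lambda^{h+3}\xi$ for a sufficiently large constant $K$, which completes the induction. Suppose otherwise. We may assume that the intersection graph is connected.

\medskip\noindent\textbf{Step 1: Nested discs.}
Some layer has a connected component $Z_0$ with $\chi(Z_0)\ge\chi(\cS)/2$. By (a), its distance $d$ from the starting vertex is at least $2$. Choose a disc $D_0$ that has $Z_0$ inside and avoids the connected union of the layers up to $d-2$. Each $z\in Z_0$ has a neighbor $f_0(z)$ in layer $d-1$, which is not inside $D_0$. So $(D_0,Z_0)$ is a grounded pair.

For $k=1,\dots,h$, apply Lemma~\ref{lem:stage} to $(D_{k-1},Z_{k-1})$. Let $E_{k,1},\dots,E_{k,c}$ be the rooms, and let $Z_k$ be a connected component of $Z'$ with the largest chromatic number. For $z\in Z_k$, let $f_k(z)\in Z_{k-1}$ be the neighbor given by (ii). The complements of the interiors of the rooms have a connected union, as they all contain $\partial D_{k-1}$. So there is a disc $D_k$ that has $Z_k$ inside and lies in the interior of every $E_{k,b}$. The string $f_k(z)$ is not inside $D_k$, and therefore $(D_k,Z_k)$ is grounded.

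By Lemma~\ref{lem:stage}(iii), we can make $\chi(Z_h)/\xi$ exceed any constant by choosing $K$ large. Note that none of the strings $f_i(z)$ lies in $Z_h$.

\medskip\noindent\textbf{Step 2: Cleaning.}
A \emph{rung} of a room $E_{k,b}$ is a piece of a string in this room with one end on a gate and the other on a wall. Fix the room, the gate and the wall. By Theorem~\ref{thm:outer}, the corresponding rungs split into $c$ families of disjoint chords. Among three chords of one family, one separates the other two, so the room contains no tripod for them. Each rung is guarded by its own string, which is not in $Z_h$. Hence by Lemma~\ref{lem:tripod}, the strings of $Z_h$ that cross a rung of any of the $ch$ rooms have chromatic number $O(\xi)$. Delete them, and let $V$ be a connected component of the rest with the largest chromatic number.

For $z\in V$ and $0\le i\le h$, fix a crossing $x_i(z)$ of $z$ and $f_i(z)$. We record the following data for $z$.
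\begin{itemize}
\item For $i<k$, the piece of $f_i(z)$ in $D_{k-1}$ through $x_i(z)$ is an outer piece, of some color $b$. It avoids the walls of $E_{k,b}$, so it lies in this room and has an end on a gate. Record $b$ and one such gate.
\item For every $k\ge1$ and every $b$, the string $f_k(z)$ is inside $D_{k-1}$ but not inside $E_{k,b}$. So its piece in $E_{k,b}$ through $x_k(z)$ has an end on a wall. Record one such wall.
\end{itemize}
There are $O(1)$ possible records. Choose $V_0\subseteq V$ on which the record is constant and $\chi(V_0)=\Omega(\chi(V))$.

\medskip\noindent\textbf{Step 3: Three strings with disjoint systems of neighbors.}

\begin{claim}\label{cl:columns}
There are $z_1,z_2,z_3\in V_0$ and a set $I\subseteq\{0,\dots,h\}$ of size $c+2$ such that the three sets $z_t\cup\bigcup_{i\in I}f_i(z_t)$ are pairwise disjoint.
\end{claim}

\begin{proof}
Let $N=r\cdot2^{(h+1)+(h+1)^2}$. We construct sets $V_0\supseteq V_1\supseteq\dots\supseteq V_N$, each with chromatic number greater than $\xi$. By (a), $V_{t-1}$ contains a clique $Q_t$ of size $r-1$. Let $Q_t^+$ consist of $Q_t$ and all strings $f_i(z)$ with $z\in Q_t$. Delete from $V_{t-1}$ the strings that intersect a member of $Q_t^+$. Classify each remaining $z$ by the set of pairs $(i,y)$ such that $y\in Q_t^+$ and $f_i(z)$ intersects $y$. Let $V_t$ be a class with the largest chromatic number. In each round, the chromatic number drops by $O(\xi)$ and then by a constant factor, so the construction succeeds if $K$ is large.

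Since $\cS$ is $K_r$-free, each $f_i(z)$ misses a member of $Q_t$. For a given $i$, the same member works for all $z\in V_t$. So there are $z_t\in Q_t$ and a set $I_t$ of at least $h/(r-1)$ indices such that $f_i(z)$ misses $z_t$ for all $i\in I_t$ and $z\in V_t$. Let $\rho_t$ be the set of pairs $(i,j)$ such that $f_i(z_t)$ intersects $f_j(z)$ for $z\in V_t$. This set does not depend on $z$.

By the pigeonhole principle, some $r$ values of $t$ have the same pair $(I_t,\rho_t)=(I^*,\rho)$. Rename the corresponding strings $z_1,\dots,z_r$, keeping their order. For $t\ne t'$, the string $z_t$ is disjoint from $z_{t'}$ and from all $f_i(z_{t'})$ with $i\in I^*$. In particular, $f_i(z_t)\ne f_j(z_{t'})$ for $i,j\in I^*$. For $t<t'$, these two strings cross exactly when $(i,j)\in\rho$.

It follows that no sequence $i_1,\dots,i_r\in I^*$ has $(i_t,i_{t'})\in\rho$ for all $t<t'$, as the strings $f_{i_t}(z_t)$ would form a $K_r$. In particular, $(i,i)\notin\rho$ for $i\in I^*$. Color a pair $i<j$ in $I^*$ red if $(i,j)\in\rho$, otherwise blue if $(j,i)\in\rho$, and otherwise green. Considering increasing and decreasing sequences, we see that there is no red or blue $K_r$. So there is a green clique $I$ of size $c+2$, which proves the claim.
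\end{proof}

\noindent\textbf{Step 4: The contradiction.}
Let $k=\max I$. Among the other $c+1$ elements of $I$, choose $i<j$ for which the pieces of $f_i$ and $f_j$ in $D_{k-1}$ have the same recorded color $b$. Let $a$ be the recorded color of the piece of $f_i$ in $D_{j-1}$. Put $E=E_{j,a}$ and $E'=E_{k,b}$. Since $E'\subseteq D_{k-1}\subseteq D_j$, the room $E'$ lies in the interior of $E$.

Let $A$ be the gate of $E$ recorded for $f_i$, and let $W$ be the wall of $E$ recorded for $f_j$. For $t=1,2,3$, form a curve $\gamma_t$ in $E$ as follows. It starts on $A$, follows $f_i(z_t)$ to $x_i(z_t)$, continues along $z_t$ to $x_j(z_t)$, and then follows $f_j(z_t)$ to $W$. These curves may cross themselves, but they are pairwise disjoint by Claim~\ref{cl:columns}. Relabel them, together with the $z_t$, so that $\gamma_2$ starts between $\gamma_1$ and $\gamma_3$ on $A$.

Consider a curve in a disc, with both ends on the boundary, that avoids $z_1$ and $z_3$. Say that it \emph{splits} them if a generic path from $z_1$ to $z_3$ in the disc crosses it an odd number of times. This parity does not depend on the path. The curve $\gamma_2$ splits $z_1$ and $z_3$ in $E$, as we see by walking along $\gamma_1$, $A$ and $\gamma_3$. Now count the crossings on a path in the interior of $E'$. It follows that one of the maximal subcurves of $\gamma_2$ in $E'$, say $\beta$, splits $z_1$ and $z_3$ in $E'$.

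Pieces of $f_k(z_1)$ and $f_k(z_3)$ join $z_1$ and $z_3$ within $E'$ to a common wall. They avoid $\beta$, so $\beta$ must have an end on this wall. Similarly, pieces of $f_i(z_1)$ and $f_i(z_3)$ join $z_1$ and $z_3$ within $E'$ to a common gate, so the other end of $\beta$ is on this gate.

The maximal subcurve that contains the passage from $x_i(z_2)$ to $x_j(z_2)$ continues in both directions along pieces of color $b$. These avoid the walls of $E'$, so this subcurve is not $\beta$. Therefore $\beta$ is a piece of $f_i(z_2)$ or of $f_j(z_2)$, and so it is a rung of $E'$. But the strings of $V$ are inside $E'$, cross no rung, and connect $z_1$ to $z_3$. This contradicts the fact that $\beta$ splits $z_1$ and $z_3$, and completes the proof.
\end{proof}

\end{document}
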